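\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}

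\begin{document}

\title[Inequalities of Kneser type]
{Inequalities of Kneser type \\ for classical groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The minimal measure of a product set in a compact classical group is
determined asymptotically as the rank tends to infinity. If the size of a set
is recorded as the radius of a spherical cap of the same measure, then radii
are superadditive under multiplication, up to an error that tends to zero
uniformly over all sets. In particular, the supremum of the measures of
product-free subsets of $\SU(n)$ is $(\frac34+o(1))^n$. This proves the
conjecture of Gowers that such sets are exponentially small, and shows that
his example has the optimal exponent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Let $G_n$, $n\ge3$, be one of the four families $\Spin(n)$, $\SO(n)$,
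$\SU(n)$, $\Sp(n)$, acting in the standard way on $\F^n$. Here $\F=\R$ for the
first two families, and $\F=\mathbb C$ and $\F=\mathbb H$ for the last two.
Set $\kappa=\dim_\R\F$. We write $\mu$ for the Haar probability measure of
$G_n$, and $\mu_*$ for inner measure. Let $v_m(r)$ be the normalized measure
of a cap of geodesic radius $r$ in the sphere $S^m$.

The \emph{radius} of a set $A\subset G_n$ is the number $\rad(A)\in[0,\pi]$
defined by
\[ v_{\kappa n-1}(\rad(A))=\mu_*(A). \]
Thus if $e\in\F^n$ is a unit vector and $d$ denotes spherical distance, then
the set $\{x\in G_n: d(xe,e)\le r\}$, which we also call a cap, has radius $r$.
The product of two such caps, of radii $a$ and $b$, lies in the cap of radius
$\min(a+b,\pi)$. The main result is that no pair of sets does appreciably
better.

\begin{theorem}\label{t:main}
There is a sequence $\eps_n\to0$ such that all nonempty measurable sets
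$A,B\subset G_n$ satisfy
\begin{equation}\label{e:main}
\rad(AB)\ \ge\ \min\big(\rad(A)+\rad(B),\,\pi\big)-\eps_n .
\end{equation}
\end{theorem}

No hypothesis is placed on the measures of $A$ and $B$. The content of
\eqref{e:main} lies at the exponential scale, since
\begin{equation}\label{e:caps}
\lim_{m\to\infty}v_m(r)^{1/m}=\sin\min(r,\pi/2),
\qquad v_m(\pi-r)=1-v_m(r).
\end{equation}
For example, if $\mu(A)\ge(\sin a)^{\kappa n}$ and
$\mu(B)\ge(\sin b)^{\kappa n}$ with $a,b>0$ and $a+b\le\pi/2$, then
$\mu_*(AB)\ge(\sin(a+b)-o(1))^{\kappa n}$. Every compact connected simple Lie
group of rank greater than $8$ is a quotient of some $G_n$ by a finite central
subgroup, and \eqref{e:main} passes to these quotients by taking preimages.

On the circle, radius is proportional to measure, and the analogue of
\eqref{e:main} is Kneser's inequality
$\mu_*(AB)\ge\min(\mu(A)+\mu(B),1)$. That inequality is valid in every compact
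connected group \cite{kneser,kemperman}. Christ and Iliopoulou \cite{CI} treat
it, for Abelian groups, as a limiting case of a Riesz-Sobolev inequality in
which arcs are the model sets. In a simple group Kneser's inequality is far
from optimal, and in Theorem~\ref{t:main} caps take over the role of arcs.

It is convenient to work with a symmetric formulation.

\begin{definition}
A \emph{trio} is an ordered triple $(A,B,C)$ of nonempty compact subsets of
$G_n$ for which $1\notin ABC$.
\end{definition}

Any cyclic permutation of a trio is a trio.

\begin{theorem}\label{t:trio}
There is a sequence $\eps_n\to0$ such that every trio in $G_n$ satisfies
\[ \rad(A)+\rad(B)+\rad(C)\le\pi+\eps_n. \]
\end{theorem}

A set $A$ is \emph{product-free} if $xy=z$ has no solution in $A$.
Gowers \cite{gowers} showed that measurable product-free subsets of $\SU(n)$
have measure $O(n^{-1/3})$. He conjectured that they are exponentially small,
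and remarked on the difficulty of improving on the example
\begin{equation}\label{e:example}
\{x:\operatorname{Re}\langle xe,e\rangle<-\tfrac12\}.
\end{equation}
The best earlier upper bound that we know is $\exp(-cn^{1/3})$, due to Ellis,
Kindler, Lifshitz, and Minzer \cite{EKLM}. They derive it from a mixing
theorem, and they show that the exponent $1/3$ cannot be improved for mixing.

\begin{corollary}\label{c:free}
The supremum of the measures of measurable product-free subsets of $G_n$ is
$\big(\tfrac{\sqrt3}2+o(1)\big)^{\kappa n}$. In particular, it is
$(\frac34+o(1))^n$ for $\SU(n)$.
\end{corollary}

The same precision is obtained in the problem of covering the group by a power
of a set, which was also studied in \cite{EKLM}.

\begin{corollary}\label{c:cover}
Fix $k\ge3$. The supremum of the measures of measurable sets $A\subset G_n$
with $A^k\ne G_n$ is $\big(\sin(\pi/k)+o(1)\big)^{\kappa n}$.
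\end{corollary}

Product sets have also been studied in a fixed group. Jing and Tran \cite{JT}
improved Kneser's inequality for semisimple groups. Jing, Tran, and Zhang
\cite{JTZ} proved that $\mu(A^2)\ge(4-o(1))\mu(A)$ in $\SO(3)$ as
$\mu(A)\to0$, answering a question of Breuillard and Green. Machado
\cite{machado} obtained the corresponding asymptotically sharp Brunn-Minkowski
inequality for small sets in each compact connected Lie group. In those
sharp results the measures tend to zero while the group is fixed. Here the
group grows, and all radii are allowed.

The strong Breuillard-Green conjecture of \cite{JTZ} predicts that
\eqref{e:main} holds for $A=B\subset\SO(3)$ with no error term. We do not prove
that conjecture, and we do not know whether $\eps_n$ can be taken to be zero
for large $n$. We give no explicit rate at which $\eps_n\to0$.

Behind Theorem~\ref{t:trio} is a structural result: a trio of sets of
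measure $e^{-O(n)}$ must be biased on a subspace of bounded dimension. For a
subspace $E\subset\F^n$, let $G_E$ be the subgroup that fixes each vector of
$E$, and let $\mu_E$ be its Haar probability measure. The density of a set $A$
in the coset $xG_E$ is
\[ \varrho_{A,E}(x)=\mu_E\{h\in G_E: xh\in A\}. \]

\begin{definition}\label{d:global}
A set $A\subset G_n$ of positive measure is \emph{$(j,\eps)$--global} if
\begin{equation}\label{e:global}
\frac1{\mu(A)}\int_A\log\frac{\varrho_{A,E}}{\mu(A)}\,d\mu\le\eps n
\end{equation}
for every subspace $E\subset\F^n$ of dimension $j$.
\end{definition}

\begin{theorem}\label{t:global}
For each $K\ge1$ there exist $j,n_0\in\mathbb N$ and $\eps>0$ with the
following property. Let $n\ge n_0$, and let $A,B,C\subset G_n$ be compact sets
of measure at least $e^{-Kn}$. Suppose that either
\begin{enumerate}
\item[(i)] $A$, $B$, and $C$ are all $(j,\eps)$--global, or
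\item[(ii)] $A$ is $(j,\eps)$--global and $\mu(C)\ge\frac12$.
\end{enumerate}
Then $1\in ABC$.
\end{theorem}

It is essential that $K$ may be arbitrarily large. The proof starts from a
random solution of $xyz=1$, whose three coordinates are pairwise independent.
We move each coordinate into its set by a transport map, and let a neighboring
coordinate absorb the displacement. A commutator identity shows that the
neighbor's distribution is hardly affected. This produces many approximate
solutions, while representation theory shows that a trio has very few.

The dichotomy between global sets and sets with a density increment is familiar
from work of Keevash, Lifshitz, Long, and Minzer \cite{KLLM}, and it underlies
the determination of the largest product-free subsets of the alternating groups
\cite{KLM}. We use an entropic version of it, and no hypercontractive estimate.

\medskip\noindent
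{\bf Organization of the paper.}\
In \S\ref{s:RS} we prove an auxiliary inequality of Riesz-Sobolev type for
functions invariant under the stabilizer of a vector. It is used in
\S\ref{s:slices} to show that a violation of Theorem~\ref{t:trio} is inherited
by suitable slices in $G_{n-1}$. The next three sections are independent of
these two. \S\ref{s:scarce} shows that approximate solutions are scarce for a
trio, \S\ref{s:transport} supplies two lemmas on transport, and
\S\ref{s:global} combines these to prove Theorem~\ref{t:global}. The remaining
results are deduced in \S\ref{s:end}.

\begin{notation}
The family of groups is fixed, $G=G_n$, and $n$ is assumed to be large.
Integrals over $G$ are taken with respect to $\mu$. The normalized restriction
of $\mu$ to $A$ is $\mu_A$. If $\dim E=j$ is fixed, then $G_E\cong G_{n-j}$.

The Lie algebra $\fg$ consists of skew-Hermitian matrices. It is normed by the
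negative of the Killing form, so that
$|S|^2=\omega_n\operatorname{Re}\tr S^*S$, where $\omega_n$ is $n-2$, $2n$, or
$4(n+1)$ according as $\kappa=1,2,4$. The associated distance on $G$ is also
denoted by $d$, and the intrinsic distance on $G_E$ by $d_E$. The Ricci
curvature of $G$ is $\frac14$. That of $G_E$ is
$\omega_{n-j}/4\omega_n$, which is at least $\frac18$ for large $n$.
\end{notation}

\section{A Riesz-Sobolev inequality for invariant functions}\label{s:RS}

Fix a unit vector $e\in\F^n$. Let $H$ be its stabilizer, and let
$m=\kappa(n-1)$. A function $f$ on $G$ will be called \emph{invariant} if
$f(xh)=f(x)$ for all $x\in G$ and $h\in H$.

Let $U,V,W$ be independent uniformly distributed points of $S^m$. Let
$r=d(U,V)$ and $s=d(V,W)$, and let $\theta$ be the angle at $V$. These three
variables are independent. Their densities on $[0,\pi]$ are proportional to
$\sin^{m-1}r$, $\sin^{m-1}s$, and $\sin^{m-2}\theta$, and
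\begin{equation}\label{e:cosines}
\cos d(U,W)=\cos r\cos s+\sin r\sin s\cos\theta .
\end{equation}
For $(\alpha,\beta,\gamma)=(v_m(a),v_m(b),v_m(c))$ define
\[ \Lambda(\alpha,\beta,\gamma)=\Prob\big(r\le a,\ s\le b,\ d(U,W)\le c\big). \]

\begin{proposition}\label{p:RS}
Let $f,g,\phi:G\to[0,1]$ be measurable, with $f$ and $g$ invariant. Then
\begin{equation}\label{e:RS}
\iint f(x)g(y)\phi(xy^{-1})\,d\mu(x)\,d\mu(y)
\le\Lambda\big({\textstyle\int f,\int g,\int\phi}\big).
\end{equation}
\end{proposition}

Inequalities of this type on spheres, for monotone functions of the distance as
kernels, go back to Baernstein and Taylor \cite{BT}. We need an arbitrary kernel
$\phi$, and include a proof. It compares second variations with a model
profile, as in Bavard and Pansu \cite{BP}. Test functions built from
infinitesimal translations were used in a similar way by Heilman and Tarter
\cite{HT}.

\begin{lemma}\label{l:hessian}
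Fix $\gamma\in(0,1)$. Then $\Lambda$ is a $C^2$ function of
$(\alpha,\beta)\in(0,1)^2$. Let $\zeta$ be the point of $[-1,1]$ nearest to
$(\cos c-\cos a\cos b)/(\sin a\sin b)$, and set
$p_0=\Prob(\cos\theta>\zeta)$ and $q_0=\E[\cos\theta\,\one_{\cos\theta>\zeta}]$.
Then $q_0\ge0$, and
\[
\Lambda_{\alpha\beta}=p_0,\qquad
\Lambda_{\alpha\alpha}=-\frac{v_m'(b)}{v_m'(a)}\,q_0,\qquad
\Lambda_{\beta\beta}=-\frac{v_m'(a)}{v_m'(b)}\,q_0 .
\]
Moreover, $\Lambda\ge\alpha\beta\gamma$.
\end{lemma}

\begin{proof}
The first formula follows from \eqref{e:cosines} by conditioning on $(r,s)$.
Next, $\Lambda_\alpha$ is the measure of the intersection of the cap of radius
$b$ about $V$ with the cap of radius $c$ about $U$, when $d(U,V)=a$. Move $V$
away from $U$ at unit speed. The boundary point of the first cap that is seen
from $V$ at angle $\theta$ from $U$ has outward normal velocity $-\cos\theta$.
For almost every $\theta$, it lies in the second cap precisely when
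$\cos\theta>\zeta$. Therefore $\partial_a\Lambda_\alpha=-v_m'(b)q_0$. (To
justify this, replace the indicator of the second cap by smooth functions, use
the divergence theorem, integrate in $a$, and pass to the limit. The law of
$\theta$ has no atoms.) The third formula follows by symmetry, and all three
expressions are continuous.

Since $\E\cos\theta=0$, we have $q_0\ge0$. So $\Lambda$ is concave in $\alpha$.
It equals $\alpha\beta\gamma$ at $\alpha=0$ and at $\alpha=1$, which gives the
last assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:RS}]
By approximation in $L^1$ we may assume that $\phi$ is smooth, and we may assume
that $\gamma=\int\phi\in(0,1)$. Write $Lg(x)=\int\phi(xy^{-1})g(y)\,d\mu(y)$.
The operators $L$ and $L^*$ are compact on $L^2$, have smooth range, and commute
with right translations.

Suppose that \eqref{e:RS} fails for some pair. Let
$\eta(u)=u\log u+(1-u)\log(1-u)+\log2$, a nonnegative convex function on
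$[0,1]$. For small $\delta,\tau>0$ put
\begin{gather*}
\Psi(\alpha,\beta)=\Lambda(\alpha,\beta,\gamma)
+\delta\alpha(1-\alpha)+\delta\beta(1-\beta),\\
\mathcal F(f,g)=\langle f,Lg\rangle-\tau\int\eta(f)-\tau\int\eta(g)
-\Psi\big({\textstyle\int f,\int g}\big).
\end{gather*}
The supremum of $\mathcal F$ over invariant pairs with values in $[0,1]$ is
positive. It is attained, because $\mathcal F$ is weakly upper semicontinuous.
Let $(f,g)$ be a maximizer, with integrals $(\alpha,\beta)$. Then
$\langle f,Lg\rangle>\alpha\beta\gamma$, so neither function is constant, and
$\alpha,\beta\in(0,1)$.

Vary $f$ along segments and use the convexity of $\eta$. This shows that $f$
maximizes $\int\big(f_1\,(Lg-\Psi_\alpha)-\tau\eta(f_1)\big)$ among invariant
$f_1:G\to[0,1]$. The unique pointwise maximizer is invariant, since $Lg$ is.
The same reasoning applies to $g$. Hence
\begin{equation}\label{e:EL}
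\tau\eta'(f)=Lg-\Psi_\alpha,\qquad \tau\eta'(g)=L^*f-\Psi_\beta .
\end{equation}
In particular, $f$ and $g$ are smooth and take values in a compact subset of
$(0,1)$.

Let $\fp\subset\fg$ consist of the matrices that map $e$ into $e^\perp$ and map
$e^\perp$ into $\F e$. Then $\fp\cong\F^{n-1}=\R^m$, the group $\Ad(H)$ is
transitive on its unit sphere, and $\fp$ generates $\fg$. Define
$\nabla_\fp f(x)\in\fp$ by
$\langle\nabla_\fp f(x),S\rangle=\frac{d}{du}\big|_{u=0}f(xe^{uS})$ for
$S\in\fp$. Since $f$ and $g$ are not constant, the numbers
$P=\int|\nabla_\fp f|$ and $Q=\int|\nabla_\fp g|$ are positive.

Choose $x$ and $y$ independently, with densities $|\nabla_\fp f|/P$ and
$|\nabla_\fp g|/Q$. Let $Z$ be the cosine of the angle between
$\nabla_\fp f(x)$ and $\nabla_\fp g(y)$. For $h\in H$ we have
$\nabla_\fp f(xh)=\Ad(h)^{-1}\nabla_\fp f(x)$, and likewise for $g$. So both
directions are uniformly distributed, and $Z$ has the law of $\cos\theta$. Put
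$p=\E\,\phi(xy^{-1})$ and $q=\E[\phi(xy^{-1})Z]$. Since $0\le\phi\le1$, in the
notation of Lemma~\ref{l:hessian},
\begin{equation}\label{e:bathtub}
q\le\E(Z-\zeta)_++\zeta p=q_0+\zeta(p-p_0)\le q_0+|p-p_0| .
\end{equation}

On the other hand, differentiating \eqref{e:EL} gives
$\tau\eta''(f)\nabla_\fp f=L\nabla_\fp g$ and
$\tau\eta''(g)\nabla_\fp g=L^*\nabla_\fp f$. Consequently
\[
\tau\int\eta''(f)|\nabla_\fp f|^2=\tau\int\eta''(g)|\nabla_\fp g|^2=qPQ .
\]
The functions $|\nabla_\fp f|$ and $|\nabla_\fp g|$ are bounded and invariant.
So the second derivative of $\mathcal F$ in the direction
$(|\nabla_\fp f|,\pm|\nabla_\fp g|)$ is nonpositive. By Lemma~\ref{l:hessian}
and the arithmetic-geometric mean inequality,
\[
\pm2pPQ-2qPQ
\le\Psi_{\alpha\alpha}P^2\pm2\Psi_{\alpha\beta}PQ+\Psi_{\beta\beta}Q^2
\le\pm2p_0PQ-2(q_0+2\delta)PQ .
\]
Thus $q\ge q_0+|p-p_0|+2\delta$, contrary to \eqref{e:bathtub}.
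\end{proof}

\section{Passing to slices}\label{s:slices}

\begin{definition}
A \emph{bad sequence of type $(a,b,c)$} is a family of trios $(A_n,B_n,C_n)$ in
$G_n$, indexed by an infinite set of integers $n$, such that
\[
\mu(A_n)^{1/\kappa n}\to\sin a,\qquad
\mu(B_n)^{1/\kappa n}\to\sin b,\qquad \rad(C_n)\to c,
\]
where $a,b\in(0,\pi/2]$, $c\in(0,\pi]$, and $a+b+c>\pi$.
\end{definition}

Theorem~\ref{t:trio} will follow once we know that there are no bad sequences.
By \eqref{e:caps}, the limit $c$ is unchanged if radii are computed in $S^m$,
$m=\kappa(n-1)$, instead of $S^{\kappa n-1}$. Write $\bar c=\min(c,\pi/2)$, and
associate to each type the quantity
\begin{equation}\label{e:Pi}
\begin{split}
\Pi&=1-\cos^2a-\cos^2b-\cos^2\bar c-2\cos a\cos b\cos\bar c\\
&=\sin^2a\sin^2b-(\cos\bar c+\cos a\cos b)^2 .
\end{split}
\end{equation}
It is symmetric in $(a,b,\bar c)$, and it is at most each of $\sin^2a$,
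$\sin^2b$, $\sin^2\bar c$. It is positive if and only if $a+b+\bar c>\pi$.

We will use the following elementary fact. Suppose that
$\sin a=\sin a'\sin a_1$ and $\sin b=\sin b'\sin b_1$, with all six angles in
$(0,\pi/2]$. Then $\cos^2a'+\sin^2a'\cos^2a_1=\cos^2a$, and likewise for $b$. So
by the Cauchy-Schwarz inequality,
\begin{equation}\label{e:CS1}
\cos a'\cos b'+\sin a'\sin b'\cos a_1\cos b_1\le\cos a\cos b .
\end{equation}
Subtracting $\sin a\sin b$ from both sides gives the equivalent form
\begin{equation}\label{e:CS2}
\cos a'\cos b'+\sin a'\sin b'\cos(a_1+b_1)\le\cos(a+b).
\end{equation}

Let $H\cong G_{n-1}$ be the stabilizer of a unit vector, with Haar probability
measure $\mu_H$. The \emph{slices} of a trio $(A,B,C)$ determined by $u,w\in G$
are the compact subsets
\[
A^u=H\cap u^{-1}A,\qquad B^w=H\cap Bw,\qquad C^{u,w}=H\cap w^{-1}Cu
\]
of $H$. When they are nonempty, they form a trio in $H$.

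\begin{lemma}\label{l:slice}
Consider a bad sequence of type $(a,b,c)$, and choose a unit vector in $\F^n$
for each $n$. Along a subsequence, there are slices that form a bad sequence of
some type $(a_1,b_1,c_1)$ with $a_1\ge a$ and $b_1\ge b$. If $\Pi>0$, then the
corresponding quantity $\Pi_1$ satisfies
$\Pi_1/\sin^2a_1\ge\Pi/\sin^2a$.
\end{lemma}

\begin{proof}
We suppress the index $n$ and pass to subsequences freely. The function
$u\mapsto\mu_H(A^u)$ is invariant and has mean $\mu(A)=e^{-O(n)}$. The points
at which it is below $\mu(A)/2$ contribute at most half of this mean. Divide the
remaining range into $O(n)$ dyadic intervals. We obtain an invariant set
$A'\subset G$ on which $\mu_H(A^u)$ is constant to within a factor of $2$ and
is at least $\mu(A)/2$, and on which $\mu(A')\mu_H(A^u)=e^{o(n)}\mu(A)$. We may
shrink $A'$ so that $\mu(A')\le\frac12$. Choose $B'$ in the same way for
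$w\mapsto\mu_H(B^w)$.

Write $\mu(A')=v_m(a_n')$, $\mu(B')=v_m(b_n')$, and $\mu(C)=v_m(c_n)$. We may
assume that $a_n'\to a'$ and $b_n'\to b'$. Then, uniformly for $u\in A'$ and
$w\in B'$,
\[
\mu_H(A^u)^{1/m}\to\sin a_1,\qquad \mu_H(B^w)^{1/m}\to\sin b_1,
\]
where $\sin a=\sin a'\sin a_1$ and $\sin b=\sin b'\sin b_1$. In particular,
$a_1\ge a$ and $b_1\ge b$.

By invariance of $A'$ and $B'$, the average of $\mu_H(C^{u,w})$ over
$A'\times B'$ equals the average of $\one_C(wu^{-1})$. Apply
Proposition~\ref{p:RS} to $\one_{A'}$, $\one_{B'}$, and
$\phi(z)=1-\one_C(z^{-1})$. We conclude that there exist $u\in A'$ and $w\in B'$
for which $\gamma_1=\mu_H(C^{u,w})$ satisfies
\begin{equation}\label{e:gamma1}
1-\gamma_1\le
\Prob\big(d(U,W)\le\pi-c_n\ \big|\ r\le a_n',\ s\le b_n'\big).
\end{equation}
Let $c_1$ be the limit of the radii of these sets $C^{u,w}$.

Since $a_n',b_n'\le\pi/2$, the conditional law of $(r,s)$ in \eqref{e:gamma1}
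concentrates at $(a',b')$. Put
\[ \zeta=\frac{\cos c+\cos a'\cos b'}{\sin a'\sin b'} . \]
By \eqref{e:cosines}, for any $\zeta'$ with $\max(\zeta,0)<\zeta'<1$,
\[
\gamma_1\ge(1-o(1))\,\Prob(\cos\theta\le-\zeta')
=(1-\zeta'^2)^{m/2}e^{o(m)} .
\]
Therefore
\begin{equation}\label{e:c1}
\cos\bar c_1\le\max(\zeta,0).
\end{equation}
Together with $\cos c\le\cos\bar c$ and \eqref{e:CS1}, this gives
\[
0\le\sin a'\sin b'\,(\cos\bar c_1+\cos a_1\cos b_1)\le\cos\bar c+\cos a\cos b .
\]
By \eqref{e:Pi}, $\Pi_1\sin^2a'\sin^2b'\ge\Pi$. This implies the last assertion
of the lemma.

It remains to prove that $a_1+b_1+c_1>\pi$. This will also show that the slices
$C^{u,w}$ are nonempty for large $n$. The hypothesis $a+b+c>\pi$ means that
\begin{equation}\label{e:bad}
-\cos c>\cos(a+b).
\end{equation}

\medskip\noindent
{\bf Case 1:} $a_1+b_1>\pi/2$. By \eqref{e:bad} and \eqref{e:CS2},
$\zeta<-\cos(a_1+b_1)$, and the right-hand side is positive. So \eqref{e:c1}
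gives $\bar c_1>\pi-a_1-b_1$.

\medskip\noindent
{\bf Case 2:} $a_1+b_1\le\pi/2$. Suppose that $c_1\le\pi-a_1-b_1$. Then
$1-\gamma_1\ge\sin^m(a_1+b_1)e^{o(m)}$. The joint density of $(r,s,\theta)$ is
at most $e^{o(m)}(\sin r\sin s\sin\theta)^{m-2}$. Hence \eqref{e:gamma1} and
compactness provide numbers $r\le a'$, $s\le b'$, and $\theta\in[0,\pi]$ such
that
\begin{gather}
\sin r\sin s\sin\theta\ge\sin a'\sin b'\sin(a_1+b_1),\label{e:case2a}\\
\cos r\cos s+\sin r\sin s\cos\theta\ge-\cos c .\label{e:case2b}
\end{gather}
Let $\lambda=\sin r/\sin a'$ and $\lambda'=\sin s/\sin b'$, which belong to
$(0,1]$. Since $a_1+b_1\le\pi/2$, we have
$\sin^2a_1+\sin^2b_1\le\sin^2(a_1+b_1)$. So \eqref{e:case2a} gives
\[ (\sin a_1/\lambda)^2+(\sin b_1/\lambda')^2\le\sin^2\theta\le1 . \]
There are therefore angles $a_2\ge a_1$ and $b_2\ge b_1$ with
$\sin a_2=\sin a_1/\lambda$, $\sin b_2=\sin b_1/\lambda'$, and
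$a_2+b_2\le\pi/2$. They satisfy
\[
\sin(a_2+b_2)\le\frac{\sin a_1\cos b_1+\cos a_1\sin b_1}{\lambda\lambda'}
\le\sin\theta ,
\]
so $\theta\ge a_2+b_2$. Now $\sin a=\sin r\sin a_2$ and $\sin b=\sin s\sin b_2$.
By \eqref{e:CS2}, the left-hand side of \eqref{e:case2b} is at most
$\cos(a+b)$. This contradicts \eqref{e:bad}.
\end{proof}

\begin{proposition}\label{p:increment}
Let $j\in\mathbb N$ and $\eps>0$. Suppose that in a bad sequence of type
$(a,b,c)$, infinitely many of the sets $A_n$ fail to be $(j,\eps)$--global.
Then there is a bad sequence of some type $(a_*,b_*,c_*)$ with
\[ \sin a_*\ge e^{\eps/2\kappa}\sin a,\qquad b_*\ge b . \]
If $\Pi>0$, then also $\Pi_*\ge e^{\eps/\kappa}\Pi$.
\end{proposition}

\begin{proof}
Choose $K$ so that $\mu(A_n)\ge e^{-Kn}$ for large $n$. Let $A=A_n$, and let $E$
be a $j$--dimensional subspace for which \eqref{e:global} fails. The function
$\varrho_{A,E}$ is upper semicontinuous, so the set
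\[ A^\circ=\{x\in A:\varrho_{A,E}(x)\ge e^{\eps n/2}\mu(A)\} \]
is compact. The integrand in \eqref{e:global} is at most $Kn$, so
$\mu(A^\circ)\ge\eps\mu(A)/2K$. Thus replacing $A$ by $A^\circ$ leaves a bad
sequence of the same type.

Apply Lemma~\ref{l:slice} $j$ times, to the successive vectors of an orthonormal
basis of $E$. The first set of the resulting trio is nonempty and has the form
$G_E\cap u^{-1}A^\circ$. Since $\varrho_{A,E}$ is constant on cosets of $G_E$,
this set has $\mu_E$--measure $\varrho_{A,E}(u)\ge e^{\eps n/2}\mu(A)$. This
gives the bound for $\sin a_*$. The other two conclusions follow from
Lemma~\ref{l:slice}.
\end{proof}

\section{Approximate solutions are scarce}\label{s:scarce}

We first recall some facts about entropy and transport. Relative entropy is
denoted by $D(\nu\|\nu')$, and $D(\nu)=D(\nu\|\mu)\ge0$. For a random element
$X$ of $G$ or of $G^2$, $D(X)$ is the entropy of its law relative to Haar
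measure, and $D(X|V)=\E\,D(\Law(X|V))$. The left-hand side of \eqref{e:global}
is $D(\mu_A*\mu_E)$. We use the chain rule
$D(X,Y|V)=D(X|V)+D(Y|X,V)$, and the identity
\begin{equation}\label{e:MI}
D(X|V,V')=D(X|V)+I(X;V'|V),
\end{equation}
where $I$ denotes mutual information. In particular, conditioning increases $D$.
For any family of probability measures $Q_V$,
\begin{equation}\label{e:MIbound}
I(X;V'|V)\le\E\,D\big(\Law(X|V,V')\,\|\,Q_V\big).
\end{equation}
The quantity $D(X|V)$ is unchanged if $X$ is inverted, or is multiplied on
either side by a function of $V$.

Let $P_t=e^{t\Delta}$ be the heat semigroup of $G$. It is convolution with a
central symmetric probability density $p_t$. It commutes with translations, and
it increases neither $D$ nor the quadratic transport distance $W_2$. We need
three standard consequences of lower bounds for Ricci curvature; see
\cite{BGL,OV,wang}.
\begin{enumerate}
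\item[(a)] (Talagrand's inequality.) On a compact connected manifold with Ricci
curvature at least $\rho>0$ and normalized volume $\mu$, one has
$W_2(\nu,\mu)^2\le2\rho^{-1}D(\nu\|\mu)$.
\item[(b)] If $f$ is the density of $P_t\nu$, then
$\int|\nabla\log f|^2f\le D(\nu)/t$. Indeed, the left-hand side equals
$-\frac d{dt}D(P_t\nu)$ and is nonincreasing in $t$.
\item[(c)] (The logarithmic Harnack inequality.) For all probability measures
$\nu,\nu'$ on $G$, $D(P_t\nu\|P_t\nu')\le W_2(\nu,\nu')^2/4t$.
\end{enumerate}

Let $h^\vee$ be the dual Coxeter number of $G$, which is $n-2$, $n$, or $n+1$.
For an irreducible representation $\sigma$ of $G$, let $d_\sigma$ be its
dimension, and let $\lambda_\sigma$ be the eigenvalue of $-\Delta$ on its matrix
coefficients.

\begin{lemma}\label{l:casimir}
$\lambda_\sigma\le h^\vee\,d_\sigma^{\,3/(h^\vee-1)}$.
\end{lemma}

\begin{proof}
Normalize the inner product on weights so that the highest root $\vartheta$ has
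$(\vartheta,\vartheta)=2$. Let $\varpi$ be the highest weight of $\sigma$, and
let $\rho$ be half the sum of the positive roots. For each positive root $\xi$,
put $x_\xi=(\varpi,\xi)/h^\vee$, so that $0\le x_\xi\le x_\vartheta$. We have
$\sum_{\xi>0}(\varpi,\xi)^2=h^\vee(\varpi,\varpi)$ and
$(\rho,\xi)\le h^\vee-1$. Hence the formula for the Casimir eigenvalue and
Weyl's dimension formula give
\[
\lambda_\sigma=\frac{(\varpi,\varpi+2\rho)}{2h^\vee}
=\frac12\sum_{\xi>0}x_\xi(1+x_\xi),
\qquad d_\sigma\ge\prod_{\xi>0}(1+x_\xi).
\]
Let $\ell=\log d_\sigma$. Since $x\le(1+x)\log(1+x)$, it follows that
$\lambda_\sigma\le\frac12(1+x_\vartheta)^2\ell$.

There are $h^\vee-2$ disjoint pairs $\{\xi,\xi'\}$ of positive roots with
$\xi+\xi'=\vartheta$, as inspection of the classical root systems shows. For
each pair, $(1+x_\xi)(1+x_{\xi'})\ge1+x_\vartheta$. Counting $\vartheta$ itself
as well, we get $1+x_\vartheta\le e^{\ell/(h^\vee-1)}$. Finally,
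$\ell\le(h^\vee-1)e^{\ell/(h^\vee-1)}$.
\end{proof}

The next proof uses the standard estimate for quasirandom groups \cite{gowers}.
We apply it to a derivative of order proportional to $n$, which vanishes because
the sets form a trio.

\begin{lemma}\label{l:taylor}
Let $(A_1,A_2,A_3)$ be a trio in $G$, and let $f_i\in L^2(G)$ vanish outside
$A_i$. If $n$ is larger than an absolute constant and $0<t\le\frac1{20}$, then
\[
|p_t*f_1*f_2*f_3(1)|\le(20t)^{n/7}\,\|f_1\|_2\|f_2\|_2\|f_3\|_2 .
\]
\end{lemma}

\begin{proof}
Let $F=f_1*f_2*f_3$. Then
\[
\Theta(t):=p_t*F(1)
=\sum_\sigma e^{-t\lambda_\sigma}d_\sigma\tr\widehat F(\sigma).
\]
Let $f_i^\sigma$ be the $\sigma$--isotypic component of $f_i$, so that
$\|f_i^\sigma\|_2=d_\sigma^{1/2}\|\widehat f_i(\sigma)\|_{HS}$. Then
$d_\sigma|\tr\widehat F(\sigma)|\le d_\sigma^{-1/2}\prod_i\|f_i^\sigma\|_2$.
Take $k=\lfloor(h^\vee-1)/6\rfloor$. By Lemma~\ref{l:casimir},
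$\lambda_\sigma^k\le(h^\vee)^kd_\sigma^{1/2}$. Therefore
$\Theta\in C^k([0,\infty))$, and
\[
|\Theta^{(k)}|\le(h^\vee)^k\sum_\sigma\prod_i\|f_i^\sigma\|_2
\le(h^\vee)^k\prod_i\|f_i\|_2 .
\]

The function $F$ is supported in the compact set $A_1A_2A_3$, so it vanishes
near $1$. Hence $\Theta(t)=O(t^N)$ as $t\to0$ for every $N$, and the derivatives
of $\Theta$ up to order $k$ vanish at $0$. By Taylor's theorem,
$|\Theta(t)|\le(eth^\vee/k)^k\prod_i\|f_i\|_2$. For large $n$ we have
$k\ge\max(n,h^\vee)/7$, and $7e<20$.
\end{proof}

\begin{proposition}\label{p:scarce}
Let $K\ge1$ and $t=e^{-50K}/360$. Let $n$ be large, and let $(A_1,A_2,A_3)$ be a
trio in $G$ with $\mu(A_i)\ge e^{-Kn}$. Then there are no random elements
$X_1,X_2,X_3$ of $G$ and times $s_i\in[0,4t]$ such that $X_1X_2X_3=1$ and
\begin{gather}
D(X_1,X_2)\le4Kn,\label{e:cost}\\
W_2\big(\Law(X_i),P_{s_i}\mu_{A_i}\big)^2\le tn\qquad(i=1,2,3).
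\label{e:marginals}
\end{gather}
\end{proposition}

\begin{proof}
Suppose that they exist. Let $N_1,N_2,N_3$ have density $p_t$ and be independent
of one another and of $(X_1,X_2,X_3)$. Set
\[
Y_1=N_3^{-1}X_1N_1,\qquad Y_2=N_1^{-1}X_2N_2,\qquad Y_3=N_2^{-1}X_3N_3 .
\]
Then $Y_1Y_2Y_3=1$, $D(Y_1,Y_2)\le4Kn$, and $\Law(Y_i)=P_{2t}\Law(X_i)$. Let
$F_i$ be the density of $P_{s_i+2t}\mu_{A_i}$. By (c),
\[
\E\log F_i(Y_i)=D(Y_i)-D\big(\Law(Y_i)\,\|\,F_i\mu\big)\ge-n/8 .
\]
By Jensen's inequality,
\[
\log\big(F_1*F_2*F_3(1)\big)\ge\sum_i\E\log F_i(Y_i)-D(Y_1,Y_2)\ge-5Kn .
\]
Now apply Lemma~\ref{l:taylor} to the densities of the measures $\mu_{A_i}$, at
time $s_1+s_2+s_3+6t\le18t$. It bounds the left-hand side above by
$\frac n7\log(360t)+\frac32Kn$, which is less than $-5Kn$.
\end{proof}

\section{Two lemmas on transport}\label{s:transport}

The first lemma says that a smoothed measure of entropy $O(n)$ is insensitive to
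translations that fix a suitable subspace of bounded dimension. For $g\in G$,
let $g\nu$ denote the image of $\nu$ under $x\mapsto gx$. We allow the measure
to be random, for later use with conditional laws.

\begin{lemma}\label{l:insensitive}
Let $\nu$ be a random probability measure on $G$ with $\E D(\nu)\le Mn$. Let
$t>0$ and $j\in\mathbb N$. There is a nonrandom subspace $E\subset\F^n$ of
dimension $j$ such that for every $g=uh$ with $u\in G$ and $h\in G_E$,
\begin{equation}\label{e:insensitive}
\E\,W_2\big(g^{-1}P_t\nu,P_t\nu\big)^2
\le2d(u,1)^2+\frac{64M}{tj}\,d_E(h,1)^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $S\in\fg$ let $R_Sf(x)=\frac d{d\tau}\big|_{\tau=0}f(e^{\tau S}x)$. These
vector fields are divergence-free, and $[R_S,R_{S'}]=-R_{[S,S']}$. We use them
to identify tangent vectors with elements of $\fg$. Thus
$\nabla f=\sum_b(R_{e_b}f)e_b$, where $(e_b)$ is an orthonormal basis of $\fg$.

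The matrix $m_{ab}=\langle[S,e_b],e_a\rangle$ is antisymmetric. In the Killing
normalization $\sum_b\ad(e_b)^2=-1$, so
$\sum_{a,b}m_{ab}[e_a,e_b]=\sum_b[[S,e_b],e_b]=-S$. Therefore
\begin{equation}\label{e:commutator}
\dv[S,\nabla f]=\sum_{a,b}m_{ab}R_{e_a}R_{e_b}f
=\frac12\sum_{a,b}m_{ab}[R_{e_a},R_{e_b}]f=\frac12R_Sf .
\end{equation}

Let $f$ be a smooth positive probability density, and let
$f_\tau(x)=f(e^{-\tau S}x)$. Since $\partial_\tau f_\tau=-R_Sf_\tau$, the
identity \eqref{e:commutator} shows that $f_\tau$ solves the continuity equation
with velocity field $2[S,\nabla\log f_\tau]$. Moreover,
$\nabla f_\tau(x)=\Ad(e^{\tau S})\nabla f(e^{-\tau S}x)$, and $\Ad(e^{\tau S})$
is an isometry that commutes with $\ad(S)$. So the norm of this velocity in
$L^2(f_\tau\mu)$ is independent of $\tau$. Coupling $f\mu$ with $f_1\mu$ by the
flow, we obtain
\begin{equation}\label{e:bracket}
W_2\big(e^S(f\mu),f\mu\big)^2\le4\int\big|[S,\nabla\log f]\big|^2f .
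\end{equation}

Now let $f$ be the density of $P_t\nu$. Let $\Sigma=\nabla\log f(x)\in\fg$,
where $x$ is drawn from $P_t\nu$. By (b), $\E|\Sigma|^2\le Mn/t$. So the
nonnegative Hermitian matrix $J=\E\,\Sigma^*\Sigma$ has trace at most
$Mn/t\omega_n\le2M/t$. Let $E$ be spanned by eigenvectors for its $j$ largest
eigenvalues. Then $J\le2M/tj$ on $E^\perp$.

Write $h=e^S$, with $S$ in the Lie algebra of $G_E$ and $|S|=d_E(h,1)$. The
range of $S$ lies in $E^\perp$, and $(S\Sigma)^*=\Sigma S$. Hence
\[
\E\big|[S,\Sigma]\big|^2\le4\omega_n\operatorname{Re}\tr(S^*JS)
\le\frac{8M}{tj}|S|^2 .
\]
By \eqref{e:bracket}, $\E\,W_2(hP_t\nu,P_t\nu)^2\le32M|S|^2/tj$. Finally, for any
probability measure $\nu'$,
\[
W_2(g^{-1}\nu',\nu')=W_2(\nu',uh\nu')\le d(u,1)+W_2(h\nu',\nu').\qedhere
\]
\end{proof}

The second lemma says that Haar measure can be transported to a global measure
while nearly fixing any prescribed subspace of bounded dimension.

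\begin{lemma}\label{l:move}
Let $\dim E=j$, and let $n$ be large in terms of $j$. Suppose that
$D(\nu)\le Kn$ and $D(\nu*\mu_E)\le\eps n$. Then there are random elements
$x,u\in G$ and $h\in G_E$ such that $x$ has law $\mu$, the product $xuh$ has law
$\nu$, and
\[ \E\,d(u,1)^2\le8\eps n,\qquad \E\,d_E(h,1)^2\le16Kn . \]
\end{lemma}

\begin{proof}
By (a), there is a coupling of $x$, with law $\mu$, and $\bar x=xu$, with law
$\nu*\mu_E$, that satisfies the first bound. The measures $\nu$ and $\nu*\mu_E$
have the same image in $G/G_E$, and the conditional laws of $\nu*\mu_E$ on the
cosets are uniform. By the chain rule, the conditional laws of $\nu$ have
average entropy at most $Kn$ relative to these.

Each coset is isometric to $G_E$, which has Ricci curvature at least $\frac18$.
In each coset, couple $\bar x$ optimally with a point $\bar xh$ having the
conditional law of $\nu$. These couplings can be chosen measurably
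\cite[Corollary 5.22]{villani}. The second bound follows from (a).
\end{proof}

\section{When the sets are global}\label{s:global}

\begin{proof}[Proof of Theorem~\ref{t:global}]
Let $t$ be as in Proposition~\ref{p:scarce}, and set
\[
M=12K/t,\qquad \eps=t/32,\qquad j=\lceil2048MK/t^2\rceil .
\]
Write $(A_1,A_2,A_3)=(A,B,C)$, and suppose that this is a trio. We will
construct random elements that satisfy \eqref{e:cost} and \eqref{e:marginals},
contradicting Proposition~\ref{p:scarce}.

Let $\nu_i=P_t\mu_{A_i}$, so that $D(\nu_i)\le D(\mu_{A_i})\le Kn$. If $A_i$ is
$(j,\eps)$--global, then $D(\nu_i*\mu_E)\le\eps n$ whenever $\dim E=j$. In that
case Lemma~\ref{l:move} provides a pair $(x,g)$, with $g=uh$, such that $x$ has
law $\mu$ and $xg$ has law $\nu_i$. We call this pair a \emph{move to $\nu_i$
adapted to $E$}. It satisfies $\E\,d(g,1)^2\le48Kn$.

The parameters have been chosen so that the expectation of the right-hand side
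of \eqref{e:insensitive}, for such a move, is at most
\[ 16\eps n+\frac{64M}{tj}\cdot16Kn\le tn . \]
Thus if $E$ is the subspace given by Lemma~\ref{l:insensitive} for $\nu$, and if
$g$ comes from a move adapted to $E$ and is independent of $\nu$, then
\begin{equation}\label{e:harmless}
\E\,W_2\big(g^{-1}P_t\nu,P_t\nu\big)^2\le tn .
\end{equation}
Let $E_1$ and $E_2$ be the subspaces given by Lemma~\ref{l:insensitive} for the
nonrandom measures $\mu_{A_1}$ and $\mu_{A_2}$. Let $(x,g_1)$ be a move to
$\nu_1$ adapted to $E_2$. We will use the convexity of $W_2^2$ under mixtures
without further comment.

\medskip\noindent
{\bf Case (ii).} Let $y$ have law $\nu_2$ and be independent of $(x,g_1)$. Set
\[ X_1=xg_1,\qquad X_2=g_1^{-1}y,\qquad X_3=(xy)^{-1}. \]
The law of $X_1$ is $\nu_1$. By \eqref{e:harmless},
$W_2(\Law(X_2),\nu_2)^2\le tn$. The law of $X_3$ is $\mu$, and
$W_2(\mu,\mu_{A_3})^2\le8\log2\le tn$ by (a). Finally,
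\[
D(X_1,X_2)=D(X_1)+D(X_2|X_1)\le D(\nu_1)+D(X_2|x,g_1)
=D(\nu_1)+D(\nu_2)\le2Kn .
\]
This is the required contradiction.

\medskip\noindent
{\bf Case (i).} The construction is now cyclic. To control its entropy, we add
noise to one of the three moves.

\medskip\noindent
{\it Step 1: The noisy move.}
Let $(z',g')$ be a move to $\nu_3$ adapted to $E_1$. Let $N$ and $N'$ have
densities $p_t$ and $p_{2t}$, and be independent of one another and of
$(z',g')$. Put
\[ g_3=g'N,\qquad z=N'z' . \]
Then $z$ has law $\mu$, and $zg_3$ has law $P_{3t}\nu_3=P_{4t}\mu_{A_3}$.

Let $\lambda$ be the conditional law of $z'$ given $g_3$. It is a random
measure, determined by $g_3$, and the conditional law of $z$ given $g_3$ is
$P_{2t}\lambda$. By data processing, \eqref{e:MIbound}, and (c),
\[
\E D(\lambda)=I(z';g_3)\le I(g';g_3)\le\E\,d(g',1)^2/4t\le Mn .
\]
Let $E_3$ be the subspace given by Lemma~\ref{l:insensitive} for $\lambda$, and
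let $(y,g_2)$ be a move to $\nu_2$ adapted to $E_3$.

\medskip\noindent
{\it Step 2: The coupling.}
We have specified the laws of the three pairs $(x,g_1)$, $(y,g_2)$, and
$(z,g_3)$. Realize them jointly as follows. Let $x$ and $y$ be independent with
law $\mu$, and let $z=(xy)^{-1}$. Given $(x,y,z)$, draw $g_1,g_2,g_3$
independently from their conditional laws given $x,y,z$, respectively. Any two
of $x,y,z$ are independent, and therefore any two of the three pairs are
independent. Define
\[
X_1=g_3^{-1}xg_1,\qquad X_2=g_1^{-1}yg_2,\qquad X_3=g_2^{-1}zg_3 .
\]
Then $X_1X_2X_3=1$.

\medskip\noindent
{\it Step 3: The marginals.}
Since $g_1$ is independent of $yg_2$, \eqref{e:harmless} gives
$W_2(\Law(X_2),\nu_2)^2\le tn$.

Next, $g_3$ is independent of $xg_1$, and $g_3^{-1}$ has the law of
$N^{-1}g'^{-1}$. So the law of $X_1$ is the average of $P_t(g'^{-1}\nu_1)$ over
$g'$. By \eqref{e:harmless}, $W_2(\Law(X_1),P_t\nu_1)^2\le tn$.

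Finally, $g_2$ is independent of $(z,g_3)$, so
\begin{equation}\label{e:lambda}
\E\,W_2\big(g_2^{-1}P_t\lambda,P_t\lambda\big)^2\le tn .
\end{equation}
The same bound holds with $P_{2t}$ in place of $P_t$. Conditionally on
$(g_2,g_3)$, the laws of $X_3$ and of $zg_3$ are the right translates by $g_3$
of $g_2^{-1}P_{2t}\lambda$ and of $P_{2t}\lambda$. Hence
$W_2(\Law(X_3),P_{4t}\mu_{A_3})^2\le tn$. This proves \eqref{e:marginals}, with
$(s_1,s_2,s_3)=(2t,t,4t)$.

\medskip\noindent
{\it Step 4: The entropy.}
Put $x_1=xg_1$, $y_1=yg_2$, and $w=g_2^{-1}z$. Then $xy_1w=1$,
$X_1=g_3^{-1}x_1$, and $X_3=wg_3$. We have
\[ D(w|g_3)\le D(w|g_2,g_3)=D(z|g_3)<\infty . \]
The change of variables from $(X_1,X_2)$ to $(X_1,X_3)$ preserves Haar measure.
Therefore
\begin{equation}\label{e:ent1}
\begin{split}
D(X_1,X_2)&=D(X_3)+D(X_1|X_3)\le D(X_3)+D(x_1|w,g_3)\\
&=D(X_3)+D(x_1,w|g_3)-D(w|g_3).
\end{split}
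\end{equation}

The pair $(x,g_1)$ is independent of $g_3$. Given $x$, the element $g_1$ is
independent of $(w,g_3)$. Hence
\begin{equation}\label{e:ent2}
\begin{split}
D(x_1,w|g_3)&\le D(x_1|g_3)+D(w|x,g_1,g_3)=D(\nu_1)+D(w|x,g_3)\\
&=D(\nu_1)+D(y_1|x,g_3)=D(\nu_1)+D(x,y_1|g_3).
\end{split}
\end{equation}
The last equality uses $D(x|g_3)=0$. In the same way,
\begin{equation}\label{e:ent3}
\begin{split}
D(x,y_1|g_3)&\le D(y_1|g_3)+D(x|y,g_2,g_3)=D(\nu_2)+D(x|y,g_3)\\
&=D(\nu_2)+D(z|y,g_3)=D(\nu_2)+D(z|g_3).
\end{split}
\end{equation}
By \eqref{e:MI}, \eqref{e:MIbound}, (c), and \eqref{e:lambda},
\begin{equation}\label{e:ent4}
D(z|g_3)-D(w|g_3)=I(w;g_2|g_3)
\le\E\,D\big(g_2^{-1}P_{2t}\lambda\,\|\,P_{2t}\lambda\big)\le n/4 .
\end{equation}
Also $D(X_3)\le D(zg_3)\le Kn$, because $g_2$ is independent of $zg_3$. Combining
\eqref{e:ent1}--\eqref{e:ent4} gives
\[ D(X_1,X_2)\le3Kn+n/4\le4Kn . \]
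This is \eqref{e:cost}, and the proof is complete.
\end{proof}

\section{Conclusion of the proofs}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{t:trio}]
Suppose that for some $\eta>0$ and infinitely many $n$, there is a trio in $G_n$
whose radii have sum at least $\pi+\eta$. Two sets whose measures have sum
greater than $1$ have product $G_n$. So any two of the three radii have sum at
most $\pi$. It follows that each radius is at least $\eta$, and that at most one
exceeds $\pi/2$. After permuting cyclically and passing to a subsequence, we
obtain a bad sequence. We show in two steps that this is impossible.

\medskip\noindent
{\it Step 1: No bad sequence has $\Pi>0$.}
Otherwise let $\Pi_0\in(0,1]$ be the supremum of $\Pi$ over all bad sequences.
If $\Pi>\Pi_0/2$, then $\sin^2a$, $\sin^2b$, and $\sin^2\bar c$ all exceed
$\Pi_0/2$. So all three sets eventually have measure at least $e^{-Kn}$, where
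$K\ge1$ depends only on $\Pi_0$. Let $j$ and $\eps$ be given by
Theorem~\ref{t:global} for this $K$, and choose a bad sequence with
\[ \Pi>\max\big(\tfrac12,e^{-\eps/\kappa}\big)\,\Pi_0 . \]
By Theorem~\ref{t:global}(i), for each large $n$ one of its three sets is not
$(j,\eps)$--global. Pass to a subsequence and permute cyclically, so that this
set is $A_n$. Since $\Pi$ is symmetric and positive, the result is again a bad
sequence, with the same value of $\Pi$. Proposition~\ref{p:increment} now yields
a bad sequence with $\Pi_*>\Pi_0$, a contradiction.

\medskip\noindent
{\it Step 2: There is no bad sequence.}
By Step 1, every bad sequence has $c>\pi/2$, and so eventually has
$\mu(C_n)\ge\frac12$. Suppose that there is one, of type $(a_0,b_0,c_0)$.
Consider all bad sequences with $a\ge a_0$ and $b\ge b_0$, and let $s_0$ be the
supremum of $\sin a$ over this class. All of their sets eventually have measure
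at least $e^{-Kn}$, where $K\ge1$ depends only on $a_0$ and $b_0$. Let $j$ and
$\eps$ be given by Theorem~\ref{t:global}, and choose a member of the class with
$\sin a>e^{-\eps/2\kappa}s_0$. By Theorem~\ref{t:global}(ii), $A_n$ is not
$(j,\eps)$--global for large $n$. Proposition~\ref{p:increment} yields a member
of the class with $\sin a_*>s_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By inner regularity we may assume that $A$ and $B$ are compact. If $AB=G_n$,
there is nothing to prove. Otherwise the open set $(G_n\setminus AB)^{-1}$
contains nonempty compact sets $C$ of radius arbitrarily close to
$\pi-\rad(AB)$. Apply Theorem~\ref{t:trio} to $(A,B,C)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:free}]
If $A$ is compact, nonempty, and product-free, then $(A,A,A^{-1})$ is a trio. So
$\rad(A)\le(\pi+\eps_n)/3$, and the upper bound follows from \eqref{e:caps} and
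inner regularity.

The set \eqref{e:example} is defined by $d(xe,-e)<\pi/3$, so it has radius
$\pi/3$. If $x$ and $y$ belong to it, then
\[ d(xye,e)\le d(xye,-xe)+d(-xe,e)<2\pi/3 . \]
Hence $xy$ does not belong to it, and the set is product-free.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:cover}]
Let $A$ be compact and nonempty, with radius $a$, and suppose that
$g\notin A^k$. Then $(A^{k-2},A,Ag^{-1})$ is a trio. By Theorem~\ref{t:trio} and
repeated use of Theorem~\ref{t:main},
\[ \min\big((k-2)a,\pi\big)+2a\le\pi+(k-2)\eps_n . \]
So $a\le\pi/k+o(1)$. Conversely, the $k$th power of a cap of radius less than
$\pi/k$ is not all of $G_n$. Both bounds now follow from \eqref{e:caps} and inner
regularity.
\end{proof}

\end{document}
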